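# Galvin families and a barrier for all linear rank methods

Claude

*Autonomous unpublished manuscript*

## Abstract

Most lower bounds in algebraic complexity are proved by mapping polynomials linearly to matrices and comparing ranks. We show that every such rank measure on forms of degree $d$ in $n$ variables reaches one third of its maximum on an algebraic branching program (ABP) of width $O(nd^{10})$. This holds over every infinite field and for matrices of any size. Hence rank methods cannot separate the permanent from the determinant, separate VP from VNP, or cross the chasm at depth four. In characteristic zero, one third can be replaced by $1-\varepsilon$. We prove a similar barrier for syntactically multilinear circuits. The main tool is an algebraic version of the sliding-interval argument for Galvin's problem.

We also answer the question that motivated Håstad, Lagarde and Swernofsky's work on $d$-Galvin families: polynomial-size multilinear ABPs can compute full-rank polynomials.

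## 1. Introduction

Throughout, $F$ is an infinite field and vector spaces are finite-dimensional. Let $\mathcal P_{n,d}$ be the space of forms of degree $d$ in $n$ variables. A form, or a matrix of forms, has *width at most $w$* if it is a product $L_1\cdots L_d$ of matrices of linear forms whose inner dimensions are at most $w$. Such a product is an ABP. Widths add when ABPs are summed.

A *matrix map* on a vector space $V$ is a linear map $M$ from $V$ to matrices of some fixed size. For $Z\subseteq V$, put
$$\mu_M(Z)=\max_{z\in Z}\operatorname{rank}M(z).$$
If $g$ is a sum of $s$ members of a set $\mathcal S$ of simple polynomials, then
$$s\ \ge\ \operatorname{rank}M(g)/\mu_M(\mathcal S).\tag{1}$$
This is a *rank method* in the sense of Efremenko, Garg, Oliveira and Wigderson [EGOW]. Examples include coefficient matrices, partial derivatives, shifted and projected shifted partial derivatives, and Young flattenings.

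Håstad, Lagarde and Swernofsky [HLS] studied one rank-based route to lower bounds for multilinear ABPs. They showed that it fails because small $d$-Galvin families exist. We show that Galvin families obstruct rank methods in general.

### Previous results

**Arbitrary rank methods.** By [EGOW], rank methods cannot prove lower bounds above $2^dn^{\lfloor d/2\rfloor}$ for tensor rank, or above $(d+1)\binom{n+\lfloor d/2\rfloor}{n}$ for Waring rank. Extensions and geometric explanations appear in [GMOW, Bu]. These thresholds leave room for superpolynomial lower bounds on general circuits, and [EGOW] suggest seeking barriers for other models. The algebraic natural proofs barrier [FSV, GKSS] concerns general circuits, but it is conditional.

**Particular measures.** Shifted partial derivatives cannot separate the permanent from the determinant [ELSW] or from iterated matrix multiplication [GL]. They give $n^{\Omega(\sqrt d)}$ lower bounds for homogeneous depth-four circuits of bottom fan-in $\sqrt d$ [GKKS, KSS], even for iterated matrix multiplication [FLMS]. An explicit bound of $n^{\omega(\sqrt d)}$ would imply $\mathrm{VP}\ne\mathrm{VNP}$ [AV, Ta]. To my knowledge, it was open whether some other rank measure could achieve this.

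**Multilinear computation.** A circuit is *syntactically multilinear* if the two subcircuits below each product gate use disjoint variables. A *multilinear ABP* is a layered graph with linear forms on its edges, in which each variable occurs on at most one edge of any path. It computes the sum, over source-to-sink paths, of the products of the labels.

A multilinear polynomial in $n$ variables is *full-rank* if its $2^{n/2}\times2^{n/2}$ coefficient matrix is invertible for every partition of the variables into equal halves. Polynomial-size syntactically multilinear circuits compute such polynomials [Raz, RY]. Whether multilinear ABPs can do so was left open in [HLS].

Fabris, Limaye, Srinivasan and Yehudayoff [FLSY] related this question to *balanced-chain set systems* and obtained size $n^{O(\log n/\log\log n)}$. The known lower bounds are roughly quadratic [AKV]. Kush announced a polynomial upper bound, but retracted it in May 2026 because of a gap in the proof [Ku].

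### New results

Put $w=w(n,d)=6(n+1)(2d)^{10}$.

**Theorem 1.** For every matrix map $M$ on $\mathcal P_{n,d}$, there is a form $f$ of width at most $w$ with
$$\operatorname{rank}M(f)\ \ge\ \tfrac13\,\mu_M(\mathcal P_{n,d}).$$

The coefficient choices for which an ABP satisfies this inequality form a nonempty Zariski-open set. A single $f$ therefore works for any finite collection of maps. Thus the theorem also covers arguments that choose $M$ from a finite collection after seeing the circuit, as with random partitions or random zero-restrictions.

**Corollary 2.**

1. If every form of width $w$ in $\mathcal P_{n,d}$ is a sum of $s$ members of $\mathcal S$, then the bound (1) is at most $3s$ for all $M$ and all $g\in\mathcal P_{n,d}$.
2. If $\mathcal S$ consists of the degree-$d$ products of forms of degree at most $t$, then (1) is at most $3w^{\lceil d/t\rceil-1}$. For $t=\lceil\sqrt d\rceil$, this is $(nd)^{O(\sqrt d)}$.
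3. For every matrix map $M$ on $\mathcal P_{m^2,m}$, some form $f$ of determinantal complexity $O(m^{13})$ satisfies $\operatorname{rank}M(f)\ge\frac13\operatorname{rank}M(\mathrm{per}_m)$.

The barrier persists for small rank gaps and for nonlinear maps of low degree.

**Theorem 3.** Suppose $\operatorname{char}F=0$.

1. Let $P$ be a matrix whose entries are homogeneous polynomials of degree $c$ on $\mathcal P_{n,d}$. Some form of width at most $cw$ attains at least $6^{-c}$ times the maximum rank of $P$.
2. For every matrix map $M$ on $\mathcal P_{n,d}$ and $0<\varepsilon<1$, some form of width at most $2^{O(1/\varepsilon)}w$ attains rank at least $(1-\varepsilon)\mu_M(\mathcal P_{n,d})$.

The last two theorems concern multilinear computation.

**Theorem 4.** For every matrix map on the multilinear polynomials in $n$ variables, some syntactically multilinear circuit of size $n^{O(1)}$ attains at least one third of the maximum rank.

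**Theorem 5.** For every even $n$, there is a family $\mathcal X$ of $n^{O(1)}$ subsets of $[n]$ with the following property. For every $\chi:[n]\to\{\pm1\}$ with sum zero, $\mathcal X$ contains a chain
$$\varnothing=C_0\subset C_1\subset\cdots\subset C_n=[n],\qquad |C_i|=i,\qquad \Big|\sum_{a\in C_i}\chi(a)\Big|\le1.$$
Consequently, some multilinear ABP of size $n^{O(1)}$ computes a full-rank polynomial.

All implied constants are absolute. Sections 2–4 prove Theorem 1 and Corollary 2. Sections 5–7 prove Theorems 3–5, and Section 7 can be read on its own.

## 2. Linear algebra

View the values of a matrix map as bilinear forms on $R\times C$. A *restriction* replaces $R$ and $C$ by subspaces. Its *cost* is the sum of their codimensions. A restriction lowers any rank by at most its cost. Restrictions can be combined by intersecting subspaces, and their costs at most add.

Let $\tau(M)$ be the least cost of a restriction that makes $M$ identically zero. For $v\in V$, let $M_v$ be the restriction of $M$ to the left and right kernels of $M(v)$. This restriction has cost $2\operatorname{rank}M(v)$.

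The first lemma goes back to Flanders [Fl].

**Lemma 6.** For all $u,v\in V$, there is $s\in F$ with
$$\operatorname{rank}M(v+su)\ge\operatorname{rank}M(v)+\operatorname{rank}M_v(u).$$
Moreover, $\mu_M(V)\le\tau(M)\le2\mu_M(V)$.

*Proof.* Choose bases with $M(v)=\operatorname{diag}(I,0)$. The Schur complement of the upper left block of $M(v+su)$ is $s(M_v(u)+O(s))$. This proves the first inequality over $F(s)$, and hence for all but finitely many $s\in F$.

If $v$ has maximum rank, it follows that $M_v=0$, so $\tau(M)\le2\mu_M(V)$. Finally, $\mu_M(V)\le\tau(M)$ because a restriction lowers rank by at most its cost. ∎

### Dense sets

Call $Z\subseteq V$ **$K$-dense** if $\mu_M(V)\le K\mu_M(Z)$ for every matrix map $M$ on $V$. Supersets of $K$-dense sets are $K$-dense. So are their images under surjective linear maps.

The next lemma uses greedy rank augmentation, as in [BJP].

**Lemma 7.**

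1. Let $K$ be a positive integer. If $Z$ is $K$-dense and closed under scalar multiplication, then the sums of $K$ elements of $Z$ form a $3$-dense set.
2. Let $\Phi:U\times U'\to V$ be bilinear, and let $Z\subseteq U$ and $Z'\subseteq U'$ be $3$-dense. For every matrix map $M$ on $V$,
$$\mu_M(\Phi(Z,Z'))\ge\tfrac19\,\mu_M(\Phi(U,U')).$$

*Proof.* (1) Fix $M$, put $\mu=\mu_M(V)$, and start with $v=0$. If $\operatorname{rank}M(v)<\mu/3$, then $M_v$ has maximum rank greater than $\mu/3$. Some $z\in Z$ therefore has $\operatorname{rank}M_v(z)\ge\mu/(3K)$. By Lemma 6, adding a multiple of $z$ to $v$ raises the rank by at least this amount. After at most $K$ steps, the rank is at least $\mu/3$.

(2) With either argument fixed, $M(\Phi(u,u'))$ is a matrix map in the other. Replace $u$ by an element of $Z$, and then $u'$ by an element of $Z'$. Each replacement loses at most a factor of three. ∎

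### Two directions of factorization

For a matrix map $X$ on $U\otimes V$, let $\operatorname{rk}(X;U|V)$ be the least $r$ such that
$$X(u\otimes v)=P(u)Q(v),$$
where $P,Q$ are matrix maps and the inner dimension of the product is $r$. Define $\operatorname{rk}(X;V|U)$ in the same way using products $P'(v)Q'(u)$. The order matters.

Equivalently, $\operatorname{rk}(X;U|V)$ is the rank of $X$ as a bilinear form on $(R\otimes U)\times(V\otimes C)$. It is subadditive in $X$ and does not increase under restriction. Moving a tensor factor of dimension $\nu$ across the bar multiplies it by at most $\nu$, as one sees by expanding that factor in a basis.

The following is a bilinear version of the decomposition in [EGOW].

**Lemma 8.** Suppose $\operatorname{rank}M(u\otimes v)\le r$ for all $u\in U$ and $v\in V$. After a restriction of cost at most $2r$, we have $M=X+Y$ with
$$\operatorname{rk}(X;U|V)\le r,\qquad \operatorname{rk}(Y;V|U)\le r.$$

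*Proof.* We may assume that rank $r$ is attained at $u_0\otimes v_0$, and that $M(u_0\otimes v_0)=\operatorname{diag}(I_r,0)$. The matrix
$$N=M\big((u_0+su)\otimes(v_0+s'v)\big)$$
has rank at most $r$ over $F(s,s')$, since $F$ is infinite. In block notation, this gives $N_{22}=N_{21}N_{11}^{-1}N_{12}$ over $F[[s,s']]$.

The blocks $N_{21}$ and $N_{12}$ have zero constant term, while $N_{11}$ has constant term $I_r$. Comparing coefficients of $ss'$ gives
$$M_{22}(u\otimes v)=M_{21}(u\otimes v_0)M_{12}(u_0\otimes v)+M_{21}(u_0\otimes v)M_{12}(u\otimes v_0).$$
Restrict to the lower right block, and take these two summands as $X$ and $Y$. ∎

A map that factors in both directions has small rank on the whole tensor product.

**Lemma 9.** For every matrix map $X$ on $U\otimes V$,
$$\tau(X)\le2\big(\operatorname{rk}(X;U|V)+\operatorname{rk}(X;V|U)\big).$$

*Proof.* Write $X(u\otimes v)=P(u)Q(v)=P'(v)Q'(u)$, with inner dimensions $r$ and $r'$. Let $T=\sum_{i=1}^k u_i\otimes v_i$ be any tensor.

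On the exterior algebra of $F^k$, let $a_i$ be exterior multiplication by the $i$th basis vector. Let $b_j$ be contraction with the $j$th dual basis vector. In every characteristic,
$$a_ib_j+b_ja_i=\delta_{ij}I.$$
Taking Kronecker products, we obtain
$$
\begin{aligned}
X(T)\otimes I
&=\sum_{i,j}X(u_i\otimes v_j)\otimes(a_ib_j+b_ja_i)\\
&=\Big(\sum_iP(u_i)\otimes a_i\Big)\Big(\sum_jQ(v_j)\otimes b_j\Big)\\
&\qquad+\Big(\sum_jP'(v_j)\otimes b_j\Big)\Big(\sum_iQ'(u_i)\otimes a_i\Big).
\end{aligned}
$$
The left side has rank $2^k\operatorname{rank}X(T)$. The two products have inner dimensions $2^kr$ and $2^kr'$. Hence $\operatorname{rank}X(T)\le r+r'$ for every $T$. Apply Lemma 6. ∎

## 3. An algebraic Galvin lemma

A **Galvin path** of length $\ell\ge1$ in a finite set is a sequence of subsets $S_0,\dots,S_\ell$ with $S_\ell=\overline{S_0}$, in which each step adds at most one element and removes at most one. For even $m$, the standard example in $[m]$ is
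$$S_i=\{i+1,\dots,i+m/2\},\qquad 0\le i\le m/2.\tag{2}$$

Under a balanced two-colouring, the imbalance of $S_i$ changes slowly and ends with the opposite sign. Some $S_i$ is therefore nearly balanced. An arbitrary matrix map comes with no colouring, but the summands $X$ and $Y$ of Lemma 8 can play the roles of the two signs.

**Lemma 10.** Let $V_1,\dots,V_m$ have dimension at most $\nu$, and let $A,B$ have dimension at most $t$, where $\nu,t\ge1$. Write $V_S=\bigotimes_{j\in S}V_j$. For any Galvin path $S_0,\dots,S_\ell$ in $[m]$, the set
$$Z=\bigcup_{i=0}^{\ell}\{g\otimes h:\ g\in A\otimes V_{S_i},\ h\in V_{\overline{S_i}}\otimes B\}$$
is $(8t+12\nu\ell)$-dense in $A\otimes V_{[m]}\otimes B$.

*Proof.* Fix $M$ and put $r=\mu_M(Z)$. We make $M$ zero by three rounds of restrictions. Abbreviate $A\otimes V_S$ to $AS$, and $V_S\otimes B$ to $SB$.

*Round 1: decompose at each set.* Apply Lemma 8 to each $S_i$ and combine the restrictions. At total cost at most $2r(\ell+1)$, we obtain $M=X_i+Y_i$ for all $i$, where
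$$\operatorname{rk}(X_i;AS_i\,|\,\overline{S_i}B)\le r,\qquad
\operatorname{rk}(Y_i;\overline{S_i}B\,|\,AS_i)\le r.\tag{3}$$

*Round 2: make the decompositions agree.* For $1\le i\le\ell$, put
$$\Delta_i=X_i-X_{i-1}=Y_{i-1}-Y_i,\qquad T=S_i\cap S_{i-1}.$$
Each of $S_i,S_{i-1}$ differs from $T$ by at most one element. The two expressions for $\Delta_i$ therefore give, respectively,
$$\operatorname{rk}(\Delta_i;AT\,|\,\overline TB)\le2\nu r,\qquad
\operatorname{rk}(\Delta_i;\overline TB\,|\,AT)\le2\nu r.$$
By Lemma 9, $\tau(\Delta_i)\le8\nu r$. At total cost at most $8\nu r\ell$, we make every $\Delta_i$ zero. Now all the $X_i$ equal one map $X$, and all the $Y_i$ equal one map $Y$.

*Round 3: compare the ends.* Put $S=S_0$. Since $S_\ell=\overline S$, (3) gives
$$\operatorname{rk}(X;AS\,|\,\overline SB)\le r,\qquad
\operatorname{rk}(X;A\overline S\,|\,SB)\le r.$$
Let $R,C$ be the current row and column spaces. Regard $X$ as a matrix map $\widehat X$ on $V_S\otimes V_{\overline S}$ whose values are bilinear forms on $(R\otimes A)\times(B\otimes C)$. The two inequalities say that $\widehat X$ factors in both directions with inner dimension at most $r$.

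By Lemma 9, $\widehat X$ vanishes on a pair of subspaces $L,L'$ of total codimension at most $4r$. Thus $X$ vanishes on the pair
$$\{x\in R:x\otimes A\subseteq L\},\qquad \{y\in C:B\otimes y\subseteq L'\},$$
whose total codimension is at most $4rt$. The same argument, with $A$ and $B$ exchanged, makes $Y$ zero at cost at most $4rt$.

Altogether,
$$\tau(M)\le2r(\ell+1)+8\nu r\ell+8rt\le(8t+12\nu\ell)r.$$
Lemma 6 finishes the proof. ∎

It matters that $t$ and $\nu\ell$ appear additively. Once $t$ is large enough, each halving of the degree will cost only a constant factor in width.

## 4. Proof of Theorem 1

**Proposition 11.** Let $D=2^k$, let $t\ge6nD$ be an integer, and let $p,q\le t$. The matrices of width at most $243^kt$ are $3$-dense in the space $\mathcal P_{n,D}^{p\times q}$ of $p\times q$ matrices of forms.

*Proof.* We use induction on $k$. For $k=0$, every matrix of linear forms qualifies.

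Let $k\ge1$. Multiplication of linear forms gives a surjective linear map
$$F^p\otimes\mathcal P_{n,1}^{\otimes D}\otimes F^q\longrightarrow\mathcal P_{n,D}^{p\times q}.$$
Apply Lemma 10 with the path (2), noting that $8t+6nD\le9t$. It follows that the products of a column and a row, both with entries of degree $D/2$, are $9t$-dense.

By Lemma 7(1), sums of $9t$ such products are $3$-dense. These sums are exactly the products $GH$ with
$$G\in\mathcal P_{n,D/2}^{p\times9t},\qquad H\in\mathcal P_{n,D/2}^{9t\times q}.$$

Apply the induction hypothesis to these two spaces, with $9t$ in place of $t$. By Lemma 7(2), the products $GH$ whose factors have width at most $243^{k-1}\cdot9t$ are $27$-dense. Each such product also has width at most $243^{k-1}\cdot9t$.

By Lemma 7(1) again, sums of $27$ such products are $3$-dense. Their width is at most $27\cdot243^{k-1}\cdot9t=243^kt$. ∎

*Proof of Theorem 1.* Choose $D=2^k$ with $d\le D<2d$, and add a variable $z$. Apply Proposition 11 with $p=q=1$ and $t=6(n+1)D$. Since $243^k\le D^8$, the forms of width at most $6(n+1)D^9$ are $3$-dense in $\mathcal P_{n+1,D}$.

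Taking the coefficient of $z^{D-d}$ is a linear surjection onto $\mathcal P_{n,d}$. It multiplies width by at most $D$. Indeed, write $L_i=A_i(x)+zB_i$. The required coefficient of $L_1\cdots L_D$ is a sum over the positions $i_1<\dots<i_d$ at which $A_i$ is chosen. An ABP computes this sum by recording the last chosen position together with the original inner index. Its transition block from position $i$ to position $i'>i$ is $B_{i+1}\cdots B_{i'-1}A_{i'}$, and the trailing constant matrices are absorbed into the last layer.

The resulting width is at most $6(n+1)D^{10}\le w$. ∎

*Proof of Corollary 2.* Take $f$ from Theorem 1. For part 1,
$$\operatorname{rank}M(g)\le3\operatorname{rank}M(f)\le3s\,\mu_M(\mathcal S).$$
For part 2, cut an ABP into $\lceil d/t\rceil$ blocks of length at most $t$, expand over the indices between blocks, and apply part 1. For part 3, an ABP of width $w$ and degree $d$ is the determinant of a matrix of affine forms of size $O(dw)$ [Va]. Take $n=m^2$ and $d=m$. ∎

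## 5. Proof of Theorem 3

**Part 1.** Let $\widetilde P$ be the symmetric $c$-linear map with $\widetilde P(g,\dots,g)=P(g)$, and choose $g$ maximizing $\operatorname{rank}P(g)$. Apply Theorem 1 to one argument at a time. This gives forms $f_1,\dots,f_c$ of width at most $w$ with
$$\operatorname{rank}\widetilde P(f_1,\dots,f_c)\ge3^{-c}\operatorname{rank}P(g).$$
By polarization,
$$c!\,\widetilde P(f_1,\dots,f_c)=\sum_{I\subseteq[c]}(-1)^{c-|I|}P\Big(\sum_{i\in I}f_i\Big).$$
One of these $2^c$ terms has rank at least $6^{-c}\operatorname{rank}P(g)$.

**Part 2.** Put $\mu=\mu_M(\mathcal P_{n,d})$ and $c=\lceil2/\varepsilon\rceil$. Suppose that $\rho=\operatorname{rank}M(f)<(1-\varepsilon)\mu$. We show that adding a form of width at most $cw$ raises the rank by at least $2^{-O(1/\varepsilon)}\mu$. Iterating from $f=0$ then proves the claim.

Choose bases with $M(f)=\operatorname{diag}(I_\rho,0)$. Over $F[[s]]$, the matrix $M(f+sg)$ is equivalent to $\operatorname{diag}(I_\rho,\Sigma_g)$, where $\Sigma_g$ is its Schur complement. We have
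$$\Sigma_g=\sum_{j\ge1}s^jP_j(g),$$
with $P_j$ homogeneous of degree $j$ in $g$.

Choose $g$ with $\operatorname{rank}M(g)=\mu$. Then $M(f+sg)$ has rank $\mu$ over $F(s)$, and has a nonzero $\mu\times\mu$ minor of degree at most $\mu$. The Smith normal form of $\Sigma_g$ therefore has $\mu-\rho>\varepsilon\mu$ nonzero entries $s^{e_i}$, with $\sum_i e_i\le\mu$. At least $\varepsilon\mu/2$ of the exponents are at most $c$.

Truncate $\Sigma_g$ after degree $c$. In the Smith bases, the block belonging to these exponents becomes $\operatorname{diag}(s^{e_i})(I+O(s))$, which is still nonsingular. Thus the truncation has rank at least $\varepsilon\mu/2$, and some $j\le c$ satisfies $\operatorname{rank}P_j(g)\ge\varepsilon\mu/(2c)$. By part 1, some $h$ of width at most $cw$ has
$$\operatorname{rank}P_j(h)\ge\frac{\varepsilon\mu}{2c\,6^c}.$$

Let $\sigma$ be the rank of $\Sigma_h$ over $F((s))$. By the Smith normal form, $\Sigma_h$ factors over $F[[s]]$ with inner dimension $\sigma$. Its coefficient of $s^j$ consequently has rank at most $(j+1)\sigma$. Hence
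$$\sigma\ge\frac{\varepsilon\mu}{2c(c+1)6^c}.$$
The matrix $M(f+sh)$ has rank $\rho+\sigma$ over $F(s)$, and therefore for some $s\in F$. ∎

## 6. Proof of Theorem 4

We may assume that $n$ is a power of two, by adding variables and later setting them to zero. Call $I\subseteq[n]$ *simple* if it is a union of at most $18$ intervals. There are at most $N=(n+1)^{36}$ simple sets.

**Lemma 12.** Let $I$ be simple, with $|I|=m\ge2$ a power of two. There is a Galvin path of length $m/2$ in $I$ whose sets, and their complements in $I$, are simple and have size $m/2$.

*Proof.* The case $m=2$ is immediate. For the general case, first consider a set of even size with $k$ maximal intervals. Order it cyclically and mark the first element of each interval. Slide a half-length arc to its complement. The number of marks changes by at most one at each step, so at some point both the arc and its complement have at most $\lceil k/2\rceil$ marks. Each is then a union of at most $\lceil k/2\rceil+1$ intervals.

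Applying this twice splits $I$ into four equal parts, each a union of at most six intervals. List the parts one after another, each in increasing order, and use the path (2). A cyclic half-length arc meets at most three parts, each in an initial or final segment. It is therefore simple. ∎

Choose $k=O(\log n)$ such that
$$K:=N(8+12n+24k)\le2^k,$$
and put $t=4^k$. Let $W_I=\bigotimes_{i\in I}\operatorname{span}(1,x_i)$, and define
$$\mathcal V_m=\bigoplus_{I\text{ simple},\ |I|=m}(W_I)^t.$$
A *circuit for an element of $\mathcal V_m$* means a syntactically multilinear circuit with one output per coordinate, in which outputs indexed by $I$ use only variables in $I$.

For $m=1,2,4,\dots,n$, we find $s_m$ such that the elements with circuits of size at most $s_m$ are $3$-dense in $\mathcal V_m$. We may take $s_1=O(nt)$.

Let $m\ge2$. Identify $(W_I)^t$ with $W_I\otimes(F^2)^{\otimes2k}$, a product of $m+2k$ two-dimensional spaces. Follow the path of Lemma 12 on the variable factors, and then the path (2) on the other $2k$ factors. Together these form a Galvin path of length $m/2+k$.

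Lemma 10, with $A=B=F$, gives an $(8+12n+24k)$-dense subset of $(W_I)^t$. Each of its elements is a tuple of products $g_\alpha h_\beta$, formed from $2^k$ polynomials $g_\alpha\in W_S$ and $2^k$ polynomials $h_\beta\in W_{I\setminus S}$. Here $S$ and $I\setminus S$ are simple sets of size $m/2$. By subadditivity of rank, the union of these subsets over all $I$ is $K$-dense in $\mathcal V_m$.

Fix a matrix map on $\mathcal V_m$. By Lemma 7(1), some sum $v$ of $K$ such tuples attains one third of the maximum rank. This sum involves at most $K2^k\le t$ polynomials $g_\alpha$. We can therefore store them in distinct coordinates of a single $u\in\mathcal V_{m/2}$. Store the $h_\beta$ in $u'\in\mathcal V_{m/2}$ in the same way.

Then $v=\Phi(u,u')$ for a bilinear map $\Phi:\mathcal V_{m/2}\times\mathcal V_{m/2}\to\mathcal V_m$ computable with $O(Kt)$ operations. Each of its products multiplies coordinates indexed by disjoint sets $S$ and $I\setminus S$, and contributes to an output indexed by $I$. Thus $\Phi$ preserves our requirements on circuits.

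By Lemma 7(2), an element with a circuit of size $2s_{m/2}+O(Kt)$ attains $1/27$ of the maximum rank. Such elements are therefore $27$-dense. Applying Lemma 7(1) to their scalar multiples gives
$$s_m\le54s_{m/2}+O(Kt).$$
Hence $s_n=n^{O(1)}$. Projecting $\mathcal V_n$ onto its first coordinate proves the theorem. ∎

## 7. Proof of Theorem 5

The construction in [HLS] splits buckets at random and joins the remainder of one bucket to part of the next. We repeat this operation at every scale, discarding the old boundaries each time. Each scale asks for only a constant-factor improvement in balance, which a random split provides with constant probability.

Write $\chi(S)=\sum_{a\in S}\chi(a)$, and fix $\chi$ with $\chi([n])=0$.

### Refining a chain

For $j\ge0$, put $L_j=n/2^j$ and
$$T_j=\{0,n\}\cup\{\text{odd multiples of }L_j\text{ in }(0,n)\}.$$
A *gap* of level $j$ is the interval between two consecutive points of $T_j$. A gap touching $0$ or $n$ has length $L_j$ and contains one point of $T_{j+1}$ in its interior. Every other gap has length $2L_j$ and contains two. These new points are at distance at least $L_j/2$ from each other and from the ends of the gap.

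A *good chain* of level $j$ consists of nested sets $C_x$, for $x\in T_j$, with
$$|C_x|=\lfloor x\rfloor,\qquad |\chi(C_x)|\le\sqrt{L_j}.$$
The chain $\varnothing\subset[n]$ is good at level zero.

Given a good chain and a gap $(x,y)$, a *trial* uses a uniformly random permutation of $[n]$ to order $C_y\setminus C_x$. For each new point $z$ in the gap, it proposes the set $C_z$ obtained by adding the first $\lfloor z\rfloor-\lfloor x\rfloor$ of these elements to $C_x$. The trial *succeeds* if every proposed set satisfies $|\chi(C_z)|\le\sqrt{L_{j+1}}$.

**Lemma 13.** There are absolute constants $p>0$ and $L_*\ge2$ such that a trial succeeds with probability at least $p$ whenever $L_j\ge L_*$.

*Proof.* Put $L=L_j$. Let $C_y\setminus C_x$ have $b$ elements, of which $b_+$ are positive and $b_-$ are negative. Then $|b_+-b_-|\le2\sqrt L$. The first proposal adds a uniform $a$-subset, where both $a$ and $b-a$ are $\Theta(L)$.

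Let $\beta(m,\cdot)$ be the probability mass function of the binomial distribution with parameters $m$ and $a/b$. The subset contains exactly $u$ positive elements with probability
$$\frac{\binom{b_+}{u}\binom{b_-}{a-u}}{\binom ba}
=\frac{\beta(b_+,u)\,\beta(b_-,a-u)}{\beta(b,a)}.$$
If $u=a/2+O(\sqrt L)$, all three binomial masses are evaluated within $O(\sqrt L)$ of their means. By the de Moivre–Laplace local limit theorem, each is $\Theta(L^{-1/2})$ for large $L$. This is uniform because $a/b$ is bounded away from $0$ and $1$.

The condition $|\chi(C_x)+2u-a|\le\sqrt{L/2}$ holds for $\Omega(\sqrt L)$ integers $u$, all in this range. So the first proposal meets its bound with probability $\Omega(1)$. If there is a second proposal, condition on the first and repeat the argument with that set in place of $C_x$. ∎

Let $J$ be the first level with $L_J<L_*$. Then $2^J\le n$. For each gap $G$ of each level below $J$, sample an infinite list of independent uniform permutations. These lists do not depend on $\chi$.

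Process the levels in order. In each gap $G$, use the first successful permutation in its list, and call its index $N_G$. The accepted proposals, together with $\varnothing$ and $[n]$, form a good chain of the next level.

### Each final set has a short description

Any three consecutive points of $T_{j+1}$ lie in at most two adjacent gaps of level $j$, since every gap other than the end gaps contains two new points. The sets bounding two adjacent gaps of level $j+1$ are therefore determined by the sets bounding at most two adjacent gaps of level $j$, and by the permutations used in those gaps.

Iterate this observation. Each gap $H$ of level $J$ has a collection $\mathcal A(H)$ of at most $2J$ ancestor gaps, depending only on $n$ and $H$. The two sets bounding $H$ can be recovered from the lists and the indices $(N_G)_{G\in\mathcal A(H)}$, without knowing $\chi$.

Conditional on the gaps already processed, $N_G$ is geometric with success probability at least $p$. Choose an absolute constant $\lambda>1$ such that the conditional expectation of $\lambda^{N_G}$ is always at most $2$. Markov's inequality gives
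$$\Pr\Big[\sum_{G\in\mathcal A(H)}N_G>Q\Big]\le2^{2J}\lambda^{-Q}\le n^2\lambda^{-Q}.$$
Take $Q=\lceil\log_\lambda(2n^3)\rceil$. There are at most $n$ final gaps, so with probability at least $1/2$ all these sums are at most $Q$.

Let $\mathcal Y$ contain all sets recovered from any final gap and any vector of positive indices with sum at most $Q$. There are at most $2^Q$ such vectors of a given length, so
$$|\mathcal Y|\le2n\,2^Q=n^{O(1)}.$$
The family $\mathcal Y$ does not depend on $\chi$. For each fixed balanced $\chi$, it contains a good chain of level $J$ with probability at least $1/2$.

Take the union of $n$ independent copies of $\mathcal Y$. There are fewer than $2^n$ balanced colourings, so some outcome $\mathcal Y^*$ works for all of them.

### Reducing the imbalance to one

A good chain of level $J$ has steps of bounded size and bounded imbalance. Refine it to an ordering of $[n]$. For an absolute constant $c$, every prefix then has imbalance at most $c$ and lies within Hamming distance $c$ of a member of $\mathcal Y^*$.

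List the positive elements in this ordering as $a_1,a_2,\dots$, and the negative elements as $b_1,b_2,\dots$. Every prefix of
$$a_1,b_1,a_2,b_2,\dots$$
has imbalance at most one. It differs from the old prefix of the same length in at most $c+1$ elements.

Let $\mathcal X$ consist of all sets within Hamming distance $2c+1$ of a member of $\mathcal Y^*$. This family has size $n^{O(1)}$ and has the required chains.

### The full-rank ABP

The passage from balanced chains to full-rank ABPs is due to [FLSY]. We include the short argument.

Take the even-size sets in $\mathcal X$ as vertices, with source $\varnothing$ and sink $[n]$. For each pair of vertices $S$ and $S\sqcup\{a,b\}$, add an edge $e$ labelled $y_e(x_a+x_b)$, where $y_e$ is a scalar parameter. This is a multilinear ABP of polynomial size.

Given a balanced partition, set $y_e=1$ along its chain and $y_e=0$ elsewhere. The output is $\prod_i(x_{a_i}+x_{b_i})$, with each pair crossing the partition. Its coefficient matrix is a permutation matrix.

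For each balanced partition, the determinant of the coefficient matrix is thus a nonzero polynomial in the $y_e$. Since $F$ is infinite, one assignment makes all these determinants nonzero. ∎

## 8. Limits of the results

Theorems 1 and 3 concern arguments that need a noticeable relative gap in rank, as (1) does. In characteristic zero, they give polynomial width for gaps as small as $1/\log(nd)$. They do not cover determinantal equations that detect much smaller gaps, or nonlinear measures of high degree. Nor do they cover measures chosen from an infinite family after seeing the circuit.

For multilinear ABPs, Theorem 5 rules out the full-rank approach of [HLS]. It remains open whether polynomial-size multilinear ABPs come within a constant factor of the maximum for every matrix map. If they do not, then Theorem 4 separates them from multilinear circuits, even if the witnessing map is not explicit.
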